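\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\Id}{\mathbf{1}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Hof}{\mathrm{Hof}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}

\begin{document}
\title{On the non-existence of an extremal bi-invariant metric on the
Hamiltonian group of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Up to a constant, Hofer's metric is the largest bi-invariant
Finsler metric on the group of Hamiltonian diffeomorphisms. We show that
on every closed surface this extremality fails once the Finsler condition
is dropped. There are bi-invariant metrics which are continuous in the
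$C^\infty$ topology and give every Hofer ball infinite diameter. They
can have any concave modulus of continuity weaker than Lipschitz, and
this threshold is sharp. No other metric is extremal either: given any
continuous bi-invariant metric, a second one is unbounded on all of its
balls. It follows from the construction that the Hofer completion of the
group has continuum many dense normal subgroups.
\end{abstract}

\section{Introduction and Results}

Consider a closed connected symplectic manifold $(M,\omega)$ and its
group $\Ham(M)$ of Hamiltonian diffeomorphisms. The Lie algebra of this
group is the space $\cA$ of smooth functions with zero mean. We write
$\cH$ for the Fr\'echet space of smooth functions $H$ on $[0,1]\times M$
with $H_t\in\cA$ for all $t$. The flow of $H\in\cH$ is denoted by
$\varphi_H^t$, and its time-one map by $\varphi_H$. Background material
may be found in~\cite{MS} and~\cite{P}.

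Hofer's metric is the bi-invariant metric given by
$$\rho_\Hof(\Id,\varphi)=\inf\Big\{\int_0^1\|H_t\|_\infty\,dt\ ;\
H\in\cH,\ \varphi_H=\varphi\Big\}.$$
Its non-degeneracy is due to Hofer~\cite{H} for $\R^{2n}$ and to Lalonde
and McDuff~\cite{LM} in general. Eliashberg and Polterovich~\cite{EP}
asked which other invariant norms on $\cA$ produce metrics by the same
formula. Ostrover and Wagner~\cite{OW} proved that a norm strictly weaker
than $\|\cdot\|_\infty$ produces the zero pseudo-metric. Buhovsky and
Ostrover~\cite{BO} then showed that every $C^\infty$-continuous invariant
norm is at most $C\|\cdot\|_\infty$ (see also Lempert~\cite{Le}). Hence
Hofer's metric is, up to equivalence, the only bi-invariant Finsler
metric. A stronger form of the upper bound was found by Buhovsky and
Stoki\'c~\cite[Theorem 1]{BS}: for every non-zero $u\in\cA$ there is an
integer $N$ such that each $F\in\cA$ with $\|F\|_\infty\le1$ can be
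written as
\begin{equation}\label{BS}
F=\sum_{i=1}^N u\circ\Phi_i,\qquad \Phi_i\in\Ham(M).
\end{equation}

These results concern the Lie algebra, and leave open what happens for
metrics which are not Finsler. Some regularity is needed for the problem
to make sense, since there are many discrete bi-invariant metrics, such
as commutator length~\cite{BIP}. We call a pseudo-metric on $\Ham(M)$
\emph{continuous} if it is continuous in the $C^\infty$ topology. The
familiar continuous examples, among them the spectral
metric~\cite{Sc,Oh}, are bounded by a function of Hofer's metric. This
leads to the non-linear form of the extremality problem.

\medskip
\noindent{\bf Question:} Is every continuous bi-invariant metric on
$\Ham(M)$ controlled by Hofer's metric? If not, does some other
continuous bi-invariant metric control all of them?
\medskip

The linearized question has a positive answer, even without homogeneity.
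Indeed, by~(\ref{BS}) any invariant subadditive function $p$ on $\cA$
satisfies $p(F)\le N\,p(\|F\|_\infty u)$. On the group itself, we show
that both answers are negative for every closed surface.

Let us say that $\rho'$ \emph{escapes} $\rho$ if every $\rho$-ball of
positive radius has infinite $\rho'$-diameter. In this case $\rho$
controls $\rho'$ neither topologically nor on the large scale. Throughout,
$\Sigma$ is a closed connected symplectic surface, of arbitrary genus $g$.

\begin{theorem}\label{main}
For any countable family of continuous bi-invariant pseudo-metrics on
$\Ham(\Sigma)$ there is a continuous bi-invariant metric which escapes
all of them. In particular, some continuous bi-invariant metric escapes
Hofer's metric.
\end{theorem}

The next theorem determines exactly how much regularity is needed for
Hofer's metric to be extremal. A \emph{modulus} is a continuous, concave,
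increasing function $\sigma:[0,1]\to[0,\infty)$ with $\sigma(0)=0$. As
$t\to0$, the ratio $\sigma(t)/t$ either stays bounded or tends to
infinity. We say that $\rho$ \emph{has $C^k$-modulus} $\sigma$ if
$$\rho(\Id,\varphi_H)\le\sigma(\|H\|_{C^k})\quad\text{for all }H\in\cH
\text{ with }\|H\|_{C^k}\le1,$$
where the norm is taken on $[0,1]\times M$.

\begin{theorem}\label{threshold}
Let $\sigma$ be a modulus.
\begin{enumerate}
\item[(i)] If $\sigma(t)/t\to\infty$, then some bi-invariant metric on
$\Ham(\Sigma)$ with $C^1$-modulus $\sigma$ escapes Hofer's metric.
\item[(ii)] If $\sigma(t)/t$ is bounded, then for every closed $M$ and
every $k$, each bi-invariant pseudo-metric on $\Ham(M)$ with
$C^k$-modulus $\sigma$ is at most a constant multiple of Hofer's metric.
\end{enumerate}
\end{theorem}

Part (ii) is a quick consequence of the work of Buhovsky, Ostrover and
Stoki\'c, and is included to show that (i) is sharp. Part (i) applies,
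for instance, to $\sigma(t)=t\log(e/t)$.

Our construction also has algebraic consequences. Banyaga~\cite{B} proved
that $\Ham(M)$ is simple, so that every element is a product of
conjugates of any given $f\ne\Id$ and its inverse. Buhovsky and Stoki\'c
regard~(\ref{BS}) as a bounded infinitesimal version of this theorem.
They point out that, in examples due to Khanevsky~\cite{Kh}, the number
of conjugates required is unbounded on a Hofer ball. That argument uses
quasimorphisms which are not Hofer continuous, so it does not exclude
\emph{approximation} by bounded products. We exclude this as well, and
show that simplicity is lost upon completion.

\begin{theorem}\label{completion}
Let $\rho$ be Hofer's metric on $\Ham(\Sigma)$, or any continuous
bi-invariant metric with $\rho\ge\rho_\Hof$.
\begin{enumerate}
\item[(i)] For every $f\in\Ham(\Sigma)$ and $N\in\N$, the products of at
most $N$ conjugates of $f^{\pm1}$ form a $\rho$-nowhere dense set.
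\item[(ii)] The completion of $\Ham(\Sigma)$ with respect to $\rho$ has
at least continuum many normal subgroups which contain $\Ham(\Sigma)$.
In particular, it is not simple.
\end{enumerate}
\end{theorem}

Theorem~\ref{main} is deduced from the following more precise statement.
It places the whole lattice of subsets of $\N$, taken modulo finite
sets, above any given metric.

\begin{theorem}\label{family}
Let $\rho\ge\rho_\Hof$ be a continuous bi-invariant metric on
$\Ham(\Sigma)$. There are continuous bi-invariant metrics $\rho_S$,
indexed by the subsets $S\subset\N$, with $\rho_\emptyset=\rho$ and the
following property. If $S\setminus T$ is finite, then $\rho_S\le C\rho_T$
for some constant $C$. If $S\setminus T$ is infinite, then $\rho_S$
escapes $\rho_T$.
\end{theorem}

The Floer-theoretic input is quoted from the literature. It consists of
the link spectral invariants of Cristofaro-Gardiner, Humili\`ere, Mak,
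Seyfaddini and Smith~\cite{C1} (see also~\cite{PS,Ch}), and the sharp
remainder in their Weyl law. The latter was proved in~\cite{C2} for the
sphere and by Edtmair~\cite{Ed} in every genus. The idea of using this
remainder to define a normal subgroup comes from~\cite{C2} and from Mak
and Trifa~\cite{MT}, who apply it to groups of hameomorphisms. These are
the closest precedents for Theorem~\ref{completion}. The new ingredient
is a sequence of maps which the remainder detects, but which tends to the
identity in \emph{every} continuous bi-invariant metric.

We do not answer the Question for any manifold of dimension at least
four.

\medskip
\noindent{\bf Structure of the paper:}

\noindent Section 2 states the two lemmas on which the proofs rest and
explains how they interact. Theorem~\ref{family} is proved in Section 3,
and the other three theorems in Section 4. The lemmas are proved in
Section 5. In Section 6 we show that on the sphere the completions are
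not even perfect, and comment on higher dimensions.

\section{Outline of the Proofs}

It is convenient to replace a bi-invariant pseudo-metric $\rho$ by the
function $\nu(\varphi)=\rho(\Id,\varphi)$. Thus a \emph{pseudo-norm} on a
group will mean a function $\nu$ with values in $[0,\infty)$ such that
$$\nu(\Id)=0,\qquad \nu(\varphi^{-1})=\nu(\psi\varphi\psi^{-1})=\nu(\varphi),
\qquad \nu(\varphi\psi)\le\nu(\varphi)+\nu(\psi).$$
It is a \emph{norm} if it vanishes only at $\Id$. Hofer's norm is
denoted by $\nu_\Hof$. Sums of pseudo-norms are pseudo-norms, and so are
suprema, provided that they are finite.

A pseudo-norm on $\Ham(M)$ is continuous if and only if
$\nu(\varphi_H)\to0$ as $H\to0$ in $\cH$. Here one uses that a
Hamiltonian diffeomorphism which is $C^\infty$-close to $\Id$ is
generated by a $C^\infty$-small Hamiltonian. This follows from the
discreteness of the flux group, which is classical for surfaces and is
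due to Ono~\cite{On} in general (see~\cite[Chapter 10]{MS}).

We normalize the area of $\Sigma$ to be $1$; this affects only constants.
The first lemma provides pseudo-norms $\nu_d$ which examine a
diffeomorphism at the scale of area $1/d$. Each is Lipschitz with respect
to Hofer's norm, with a constant that grows with $d$. Nevertheless they
stay bounded on any fixed smooth map.

\begin{lemma}[Pseudo-norms at small scales]\label{norms}
There are pseudo-norms $\nu_d$ on $\Ham(\Sigma)$, defined for all
integers $d\ge g+2$, such that
\begin{enumerate}
\item[(i)] $\nu_d\le d\cdot\nu_\Hof$;
\item[(ii)] $\nu_*=\sup_d\nu_d$ is finite everywhere;
\item[(iii)] $\nu_*(\varphi_H)$ is bounded for $H$ in some neighborhood
of $0$ in $\cH$.
\end{enumerate}
\end{lemma}

The second lemma concerns the same pseudo-norms, and shows that no
continuous pseudo-norm controls them uniformly.

\begin{lemma}[Many small twists]\label{twists}
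There are integers $d_m\to\infty$, functions $K_m\in\cA$ and a constant
$C$ such that
\begin{enumerate}
\item[(i)] $\|K_m\|_\infty\le C/d_m$;
\item[(ii)] $\nu_{d_m}(\varphi_{K_m}^s)\ge s$ for every $s\ge0$;
\item[(iii)] $\nu(\varphi_{K_m})\to0$ for every continuous pseudo-norm
$\nu$ on $\Ham(\Sigma)$.
\end{enumerate}
\end{lemma}

The map $\varphi_{K_m}$ consists of $m^2$ rescaled copies of a single
map of the disc, placed along a square lattice. The model map has zero
Calabi invariant, so it is a product of commutators, and the same number
of commutators serves for every $m$. A translation by half of the lattice
spacing displaces all the copies at once. This translation is
$C^\infty$-small, and the commutator estimate of~\cite{EP} gives (iii).
On the other hand, each copy contributes $1/m^2$ to a lower bound for
$\nu_{d_m}$. These contributions add up and give (ii).

The two lemmas combine as follows. By Lemma~\ref{norms}, for any weights
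$w_j\to\infty$ and any indices $m_j$, the pseudo-norm
$\sup_j\nu_{d_{m_j}}/w_j$ is continuous. We may therefore choose each
weight first, and then take $m_j$ so large that a very high power of
$\varphi_{K_{m_j}}$ is still short in the given metric. That power is
long in the new one.

\section{Proof of Theorem~\ref{family}}

Let $\nu\ge\nu_\Hof$ be the norm associated with $\rho$. The following
claim will also be used in Sections 4 and 6.

\begin{claim}\label{diagonal}
There are elements $\theta_j\in\Ham(\Sigma)$, pseudo-norms $\lambda_j$
and constants $C_j$, for $j=1,2,\dots$, such that
\begin{gather}
\lambda_j\le C_j\nu_\Hof,\qquad \lambda_j\le\nu_*/j,\label{upper}\\
\nu(\theta_j)\le2^{-j},\qquad \lambda_j(\theta_j)\ge j,\qquad
\lambda_i(\theta_j)\le2^{-j}\quad(i\ne j).\label{diag}
\end{gather}
\end{claim}

\begin{proof}[{\bf Proof of Claim~\ref{diagonal}}]
Suppose that $\theta_i$ and $\lambda_i$ have been chosen for $i<j$. Since
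$\nu_*$ is finite, there is an integer $w_j\ge j$ with
\begin{equation}\label{weights}
\nu_*(\theta_i)\le2^{-j}w_j\qquad(i<j).
\end{equation}
The pseudo-norm $\nu'=\nu+\lambda_1+\dots+\lambda_{j-1}$ is continuous,
by the first inequality in~(\ref{upper}). Lemma~\ref{twists}(iii)
therefore gives an index $m=m_j$ with
$\nu'(\varphi_{K_m})\le2^{-j}/(jw_j)$. Set
\begin{equation}\label{choice}
\theta_j=(\varphi_{K_m})^{jw_j},\qquad \lambda_j=\nu_{d_m}/w_j .
\end{equation}
Then~(\ref{upper}) follows from Lemma~\ref{norms}, and
$\lambda_j(\theta_j)\ge j$ follows from Lemma~\ref{twists}(ii). The
triangle inequality gives $\nu'(\theta_j)\le2^{-j}$, which bounds both
$\nu(\theta_j)$ and $\lambda_i(\theta_j)$ for $i<j$. Finally, if $i>j$,
then~(\ref{weights}) at step $i$ gives
$\lambda_i(\theta_j)\le\nu_*(\theta_j)/w_i\le2^{-i}\le2^{-j}$.
\end{proof}

For $S\subset\N$ define
$$\nu_S=\nu+\sup_{j\in S}\lambda_j,\qquad
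\rho_S(\varphi,\psi)=\nu_S(\varphi\psi^{-1}),$$
where the empty supremum is $0$. Since $\nu\le\nu_S\le\nu+\nu_*$, this is
a norm.

To see that it is continuous, fix $\varepsilon>0$. By
Lemma~\ref{norms}(iii) there is a constant $R$ with
$\nu_*(\varphi_H)\le R$ for all $H$ near $0$. For these $H$ we have
$\lambda_j(\varphi_H)\le\varepsilon$ whenever $j\ge R/\varepsilon$. The
remaining $\lambda_j$ are finite in number and continuous, so they too
are at most $\varepsilon$ on a smaller neighborhood.

If $S\setminus T$ is finite, then $\nu_\Hof\le\nu_T$ and~(\ref{upper})
give
$$\nu_S\le\nu_T+\sum_{j\in S\setminus T}\lambda_j\le
\Big(1+\sum_{j\in S\setminus T}C_j\Big)\nu_T .$$
On the other hand, for every $j\in S\setminus T$ we get from~(\ref{diag})
that
$$\nu_T(\theta_j)\le2^{1-j},\qquad \nu_S(\theta_j)\ge j.$$
If there are infinitely many such $j$, then every $\rho_T$-ball about
$\Id$ is $\rho_S$-unbounded. By invariance, the same holds for balls with
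any center.\qed

\section{Proofs of Theorems~\ref{main}, \ref{threshold}
and~\ref{completion}}

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
Given continuous bi-invariant pseudo-metrics $\rho^1,\rho^2,\dots$, put
$$\rho=\rho_\Hof+\sum_i2^{-i}\min\{1,\rho^i\}.$$
This is a continuous bi-invariant metric, and every $\rho^i$-ball
contains a $\rho$-ball. The metric $\rho_\N$ of Theorem~\ref{family}
escapes $\rho$, and hence escapes each $\rho^i$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{threshold}}]
(i) Let $B=\{H\in\cH\ ;\ \|H\|_{C^1}\le1\}$. The path
$(\varphi_K^t)^{-1}\varphi_H^t$ is generated by
$(H_t-K_t)\circ\varphi_K^t$. Hence, by Lemma~\ref{norms}(i), the
functions $H\mapsto\nu_d(\varphi_H)/d$ are $1$-Lipschitz in the uniform
norm. By Lemma~\ref{norms}(ii) they tend to zero pointwise. The set $B$
is totally bounded in the uniform norm, so the convergence is uniform on
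$B$. We can thus choose $\delta_d\in(0,1]$ with $\delta_d\to0$ and
$$\nu_d(\varphi_H)/d\le\min\{\|H\|_{C^1},\delta_d\}\qquad(H\in B).$$
Define
$$\lambda=\sup_d\ \frac{\sigma(\delta_d)}{\delta_d}\cdot\frac{\nu_d}{d}.$$
For $t\in[0,1]$ and $\delta\in(0,1]$ we have
$\frac{\sigma(\delta)}{\delta}\min\{t,\delta\}\le\sigma(t)$. This holds
by concavity when $t\le\delta$, and by monotonicity when $t\ge\delta$.
Therefore $\lambda(\varphi_H)\le\sigma(\|H\|_{C^1})$ on $B$. Subdividing
the time interval shows that the maps $\varphi_H$ with $H\in B$ generate
$\Ham(\Sigma)$. So $\lambda$ is finite everywhere, and is a pseudo-norm
with $C^1$-modulus $\sigma$.

Now fix $\varepsilon>0$ and let $\psi_m=\varphi_{K_m}^{\varepsilon d_m}$.
By Lemma~\ref{twists},
$$\nu_\Hof(\psi_m)\le C\varepsilon,\qquad
\lambda(\psi_m)\ge\varepsilon\,
\frac{\sigma(\delta_{d_m})}{\delta_{d_m}}\longrightarrow\infty .$$
Thus $\lambda$ is unbounded on every Hofer ball. Its zero set is then a
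proper normal subgroup of $\Ham(\Sigma)$, which is trivial by Banyaga's
theorem. Hence $\lambda$ is a norm.

(ii) The associated pseudo-norm $\nu$ is continuous. Fix a non-zero
$u\in\cA$. By assumption there is a constant $C$ with
$\nu(\varphi_u^t)\le Ct$ for all small $t>0$. Let $F\in\cA$ satisfy
$\|F\|_\infty\le1$, and write it as in~(\ref{BS}). The Trotter product
formula
$$\varphi_F^t=\lim_{l\to\infty}\big(\varphi_{u\circ\Phi_1}^{t/l}\cdots
\varphi_{u\circ\Phi_N}^{t/l}\big)^l$$
holds in the $C^\infty$ topology, and each factor is conjugate to
$\varphi_u^{t/l}$. So $\nu(\varphi_F^t)\le NCt$ for all $t\ge0$. By
rescaling, $\nu(\varphi_F^t)\le NCt\|F\|_\infty$ for every $F\in\cA$. For
$H\in\cH$, the map $\varphi_H$ is the $C^\infty$ limit of the
time-ordered products of the maps $\varphi_{H_{i/l}}^{1/l}$,
$1\le i\le l$. We conclude that
$\nu(\varphi_H)\le NC\int_0^1\|H_t\|_\infty\,dt$.
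\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{completion}}]
Take $\theta_j$ and $\lambda_j$ from Claim~\ref{diagonal}.

(i) The products in question lie in
$E=\{\varphi\ ;\ \nu_*(\varphi)\le N\nu_*(f)\}$. Each $\nu_d$ is
$\rho$-continuous, so $E$ is $\rho$-closed. For $\varphi\in E$ the
sequence $\varphi\theta_j$ tends to $\varphi$, while
$$\nu_*(\varphi\theta_j)\ge j\lambda_j(\theta_j)-\nu_*(\varphi)
\ge j^2-\nu_*(\varphi)\longrightarrow\infty.$$
Hence $E$ has empty interior.

(ii) The completion $\widehat G$ is a group, because $\rho$ is
bi-invariant. Each $\lambda_j$ is $\rho$-Lipschitz, and extends by
continuity to a pseudo-norm on $\widehat G$. For $S\subset\N$ the set
$$G_S=\{x\in\widehat G\ ;\ \sup_{j\in S}\lambda_j(x)<\infty\}$$
is therefore a normal subgroup. It contains $\Ham(\Sigma)$
by~(\ref{upper}).

Suppose that $J=S\setminus T$ is infinite. By~(\ref{diag}) the product
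$x_J=\prod_{j\in J}\theta_j$, taken in increasing order of $j$, converges
in $\widehat G$. Applying the triangle inequality and~(\ref{diag}) to the
partial products, and passing to the limit, we obtain
$$\lambda_i(x_J)\le1\quad(i\notin J),\qquad
\lambda_i(x_J)\ge i-1\quad(i\in J).$$
So $x_J\in G_T\setminus G_S$. It follows that $G_S\ne G_T$ whenever $S$
and $T$ have infinite symmetric difference, and this yields continuum
many distinct subgroups.
\end{proof}

\section{Lemmas}

We first state the facts that we quote. For $H,K\in\cH$, the paths
$\varphi_H^t\varphi_K^t$ and $(\varphi_H^t)^{-1}$ are generated by
$$(H\#K)_t=H_t+K_t\circ(\varphi_H^t)^{-1},\qquad
\overline H_t=-H_t\circ\varphi_H^t .$$
The group $\pi_1\Ham(\Sigma)$ has order two for the sphere, and is
trivial in positive genus~\cite[Section 7.2]{P}.

Let $d=g+k$ with $k\ge2$. By a \emph{$d$-link} we mean a union
$L=L_1\cup\dots\cup L_d$ of disjoint smooth circles in $\Sigma$ of the
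following kind. Of these circles, $k$ bound disjoint closed discs of area
$1/(k+1)$ each. The complement of these discs and of the other $g$
circles is connected and planar; its area is then $1/(k+1)$ as well. Such
links are admissible and monotone in the terminology of~\cite{Ed}, and
$\Ham(\Sigma)$ acts on the set of $d$-links.

\begin{theorem}[\cite{C1}, \cite{Ch}]\label{spectral}
To each $d$-link $L$ there is associated a link spectral invariant
$c_L:\cH\to\R$ with the following properties.
\begin{enumerate}
\item[(a)] $\displaystyle\frac1d\sum_{i=1}^d\int_0^1\min_{L_i}H_t\,dt\ \le\
c_L(H)\ \le\ \int_0^1\max_\Sigma H_t\,dt$.
\item[(b)] $c_L(H\#K)\le c_L(H)+c_L(K)$.
\item[(c)] $c_L(H)$ depends only on the element of the universal cover of
$\Ham(\Sigma)$ defined by the path $\varphi_H^t$.
\item[(d)] $c_{\psi(L)}(H\circ\psi^{-1})=c_L(H)$ for all
$\psi\in\Ham(\Sigma)$.
\end{enumerate}
\end{theorem}

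Properties (a)--(c) are the Lagrangian control, Hofer--Lipschitz,
subadditivity and homotopy invariance properties
of~\cite[Theorem 1.13]{C1}. In positive genus our links are those treated
by Chen~\cite{Ch}, whose invariant at the unit is $d\cdot c_L$. Property
(d) expresses that $\psi$ carries the Floer data for $(L,H)$ to Floer
data for $(\psi(L),H\circ\psi^{-1})$.

\begin{theorem}[Edtmair {\cite[Section 1.4]{Ed}}; see \cite{C2} for the
sphere]\label{weyl}
For every $H\in\cH$ and every sequence $(L^d)$, where $L^d$ is a
$d$-link, one has $c_{L^d}(H)=O(1/d)$ as $d\to\infty$.
\end{theorem}

It is essential for us that the sequence of links is arbitrary, with no
equidistribution assumption. We use only the upper bound. It holds in
this generality because $d\cdot c_L(H)$ is at most a periodic Floer
homology spectral invariant of $H$ which does not involve $L$
(see~\cite{Ch}).

\begin{proof}[{\bf Proof of Lemma~\ref{norms}}]
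Define
$$N_d(H)=d\cdot\sup_L\ \max\{c_L(H),c_L(\overline H)\},\qquad
\nu_d(\varphi)=\inf\{N_d(H)\ ;\ \varphi_H=\varphi\},$$
where $L$ runs over all $d$-links. By (a) we have $c_L(0)=0$. Since
$H\#\overline H=0$, property (b) gives $c_L(H)+c_L(\overline H)\ge0$.
Together with the upper bound in (a), this shows that
\begin{equation}\label{Nd}
0\le N_d(H)\le d\int_0^1\|H_t\|_\infty\,dt .
\end{equation}
Clearly $N_d(\overline H)=N_d(H)$. From (b) and the identity
$\overline{H\#K}=\overline K\#\overline H$ we get
$N_d(H\#K)\le N_d(H)+N_d(K)$. From (d) we get
$N_d(H\circ\psi^{-1})=N_d(H)$. Hence $\nu_d$ is a pseudo-norm, and
(\ref{Nd}) proves (i).

For (ii), fix $H$. For each $d$ choose a $d$-link $L^d$ with
$c_{L^d}(H)\ge\sup_Lc_L(H)-1/d$. Theorem~\ref{weyl}, applied to this
sequence, shows that $d\cdot\sup_Lc_L(H)$ is bounded above in $d$. The
same is true for $\overline H$. Thus
$\nu_*(\varphi_H)\le\sup_dN_d(H)<\infty$.

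For (iii), consider the sets
$E_R=\{H\in\cH\ ;\ \nu_*(\varphi_H)\le R\}$ with $R\in\N$. They are
closed by (i), and they cover $\cH$ by (ii). By Baire's theorem some
$E_R$ has an interior point $H^0$. The map $K\mapsto H^0\#K$ is
continuous, so $H^0\#K\in E_R$ for all $K$ in a neighborhood of $0$. For
such $K$,
$$\nu_*(\varphi_K)\le\nu_*(\varphi_{H^0})+\nu_*(\varphi_{H^0\#K})\le2R.
\qedhere$$
\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{twists}}]
For a small $\ell>0$, use a Darboux chart to regard a neighborhood of the
square $Q=[0,2\ell]^2$ as a subset of $\Sigma$. Choose $G\in\cA$ whose
Hamiltonian vector field on $Q$ is the unit horizontal vector field. Fix
an integer $q\ge16/\ell^2$; since $4\ell^2<1$, we have $q>64$.

Let $\Delta=\{z\in\R^2\ ;\ \pi|z|^2<2\}$. Choose a smooth function $h$
with compact support in $\Delta$ such that
$$h=q\ \text{ on }\{\pi|z|^2=1\},\qquad h\ge0\ \text{ on }
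\{\pi|z|^2\ge1\},\qquad \int_\Delta h=0 .$$
The last condition is arranged by making $h$ sufficiently negative near
the origin. None of these choices depends on $m$.

For $m\ge1$ put
$$a=\frac1{qm^2},\qquad d_m=g+qm^2-1,\qquad
P_m=\Big\{\Big(\frac{i\ell}m,\frac{j\ell}m\Big)\ ;\ 1\le i,j\le m\Big\}.$$
The discs $p+\sqrt a\,\Delta$ with $p\in P_m$ have radius
$\sqrt{2a/\pi}\le\ell/(5m)$. They are therefore disjoint and contained in
$Q$. Denote their union by $U_m$, and define
$$K_m(z)=\sum_{p\in P_m}a\,h\Big(\frac{z-p}{\sqrt a}\Big),$$
extended by zero to the rest of $\Sigma$. This function has zero mean.

\medskip
(i) We have $\|K_m\|_\infty=a\|h\|_\infty$ and $d_m\le(g+1)/a$.

\medskip
(ii) For $p\in P_m$ let $D_p$ be the closed round disc of area $a$
centered at $p$. We complete the $m^2$ circles $\partial D_p$ to a
$d_m$-link. First choose $g$ disjoint circles outside $Q$ whose
complement in $\Sigma$ is connected and planar. Removing them and the
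discs $D_p$ leaves a connected open surface of area $(qm^2-m^2)a$. Such a
surface contains smooth closed discs of any smaller area. By subdividing
one of these, we find $qm^2-m^2-1$ disjoint smooth closed discs of area
$a$ in it. Adding their boundaries produces a $d_m$-link $L$.

The function $K_m$ equals $qa=1/m^2$ on each circle $\partial D_p$. It is
non-negative outside the discs $D_p$, and hence on all the other
components of $L$. By Theorem~\ref{spectral}(a),
\begin{equation}\label{control}
d_m\,c_L(sK_m)\ge s\qquad(s\ge0).
\end{equation}
Let $H\in\cH$ be any Hamiltonian with $\varphi_H=\varphi_{K_m}^s$. The
elements of the universal cover defined by $H$ and by $sK_m$ differ by a
central element of order at most two, so their squares coincide. By
(b), (c) and~(\ref{control}),
$$2d_m\,c_L(H)\ge d_m\,c_L(H\#H)=d_m\,c_L(2sK_m)\ge2s .$$
Thus $N_{d_m}(H)\ge s$ for every such $H$, as required.

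\medskip
(iii) Let $\Ham_c(\Delta)$ be the group of Hamiltonian diffeomorphisms of
$\Delta$ generated by compactly supported Hamiltonians. For
$u\in\Ham_c(\Delta)$, let $R_m(u)$ act by
$$p+\sqrt a\,z\ \longmapsto\ p+\sqrt a\,u(z)\qquad(p\in P_m,\ z\in\Delta),$$
and by the identity outside $U_m$. If $F_t$ generates $u$, then
$\sum_paF_t((z-p)/\sqrt a)$ generates $R_m(u)$. So $R_m$ is a
homomorphism from $\Ham_c(\Delta)$ to $\Ham(\Sigma)$, and
$R_m(\varphi_h)=\varphi_{K_m}$.

The Calabi invariant of $\varphi_h$ is $\int_\Delta h=0$. By
Banyaga~\cite{B}, the kernel of the Calabi homomorphism is the commutator
subgroup of $\Ham_c(\Delta)$. Hence
$\varphi_h=\prod_{i=1}^r[u_i,v_i]$ for some $u_i,v_i\in\Ham_c(\Delta)$,
and
\begin{equation}\label{product}
\varphi_{K_m}=\prod_{i=1}^r\,[R_m(u_i),R_m(v_i)],
\end{equation}
with $r$ independent of $m$.

The map $\gamma_m=\varphi_G^{\ell/(2m)}$ translates $U_m$ horizontally by
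$\ell/(2m)$. Each translated center is at distance at least $\ell/(2m)$
from $P_m$, and the radii are at most $\ell/(5m)$. Therefore
$\gamma_m(U_m)\cap U_m=\emptyset$.

We now apply the commutator estimate of Eliashberg and
Polterovich~\cite{EP}. Let $u,v\in\Ham(\Sigma)$ be supported in $U_m$,
and put $w=[u,\gamma_m]=u\cdot\gamma_mu^{-1}\gamma_m^{-1}$. The second
factor is supported in $\gamma_m(U_m)$, so it commutes with $u$ and $v$.
Hence $[u,v]=[w,v]$. Every pseudo-norm satisfies
$\nu([x,y])\le2\min\{\nu(x),\nu(y)\}$, and so
$$\nu([u,v])\le2\nu(w)\le4\nu(\gamma_m).$$
By~(\ref{product}) we get $\nu(\varphi_{K_m})\le4r\,\nu(\gamma_m)$. Since
$\gamma_m\to\Id$ in the $C^\infty$ topology, this tends to zero whenever
$\nu$ is continuous.
\end{proof}

\section{Further Information on the Sphere and on Higher Dimensions}

On the sphere, Theorem~\ref{completion}(ii) can be sharpened. The
argument adapts the one used in~\cite{C2} to construct homomorphisms on
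groups of area-preserving homeomorphisms.

\begin{proposition}
Let $\rho\ge\rho_\Hof$ be a continuous bi-invariant metric on
$\Ham(S^2)$. Then the completion $\widehat G$ of $\Ham(S^2)$ with respect
to $\rho$ is not perfect.
\end{proposition}

\begin{proof}[{\bf Proof}]
For a $d$-link $L$ in $S^2$, the limit
$\mu_d(\varphi_H)=\lim_{l\to\infty}c_L(H^{\#l})/l$ depends only on $d$
and on $\varphi_H$. It is a homogeneous quasimorphism, it is Lipschitz
with respect to Hofer's metric, and
$$|\mu_d(\varphi\psi)-\mu_d(\varphi)-\mu_d(\psi)|\le2/d$$
(see~\cite[Section 7]{C1} and~\cite{C2}). Subadditivity gives
$-c_L(\overline H)\le\mu_d(\varphi_H)\le c_L(H)$, and so
$d|\mu_d|\le\nu_d$.

In the notation of~(\ref{choice}), put $f_j=d_{m_j}\mu_{d_{m_j}}/w_j$ and
extend it to $\widehat G$ by continuity. Then $|f_j|\le\lambda_j$, the
defect of $f_j$ is at most $2$, and $f_j(\theta_j)\ge j$
by~(\ref{control}). The bound on the defects shows that
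$x\mapsto(f_j(x))_j$ defines a homomorphism from $\widehat G$ to the
abelian group $\R^\N/\ell^\infty$.

Let $x=\prod_j\theta_j$. For each $j$ we can write $x=x'\theta_jx''$,
where $\lambda_j(x')+\lambda_j(x'')\le1$ by~(\ref{diag}). Hence
$f_j(x)\ge j-5$, and the homomorphism is non-trivial.
\end{proof}

Finally, we indicate where the dimension was used. The proof of
Lemma~\ref{twists}(iii) works in every dimension, with balls in place of
discs, and Sections 3 and 4 use nothing about $\Sigma$ beyond the two
lemmas. The two-dimensional input is the family $\nu_d$: Hofer continuous
pseudo-norms which are bounded on each smooth map and still detect
arbitrarily fine arrays of twists. We know of no such family in dimension
four or more, and our results leave open the possibility that Hofer's
metric controls all continuous bi-invariant metrics there.

\end{document}
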